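# The Weil–Petersson completion of the main cardioid and a systolic inequality for Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound McMullen's Weil–Petersson metric on the space $\mathcal B_d$ of Blaschke products from below, in every degree, in terms of the systole of the quotient torus at the attracting fixed point. In degree two this proves Ivrii's conjecture on the bi-Lipschitz type of the metric: the completion of the main cardioid adds exactly the parabolic parameters. In every degree we prove that the metric is positive definite, determine its completion outside the fibres over roots of unity, and show that an algebraic boundary point is reached by a path of finite length if and only if it is not an irrational rotation. We also compute the exact cusp asymptotics in degree two, which disproves a second conjecture of Ivrii.

## 1. Introduction

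For $d\ge2$ let $\mathcal B_d$ be the space of maps
$$f(z)=z\prod_{j=1}^{d-1}\frac{z-a_j}{1-\bar a_jz},\qquad a_j\in\mathbb D .$$
Put $p_k=\sum_j a_j^k$. Then $p_1,\dots,p_{d-1}$ are smooth coordinates on $\mathcal B_d$. Write $\lambda(f)=f'(0)$. Each $f$ is expanding on the unit circle and preserves normalized Lebesgue measure $m$.

Let $f_t$ be a smooth path with $f_0=f$. Let $h_t$ be the circle conjugacy from $f$ to $f_t$, with $h_0=\mathrm{id}$. Put
$$\Phi=\frac{d}{dt}\Big|_{t=0}\log|f_t'\circ h_t|,\qquad \chi=\int\log|f'|\,dm,\qquad \|\dot f\|_{WP}^2=\frac{\operatorname{Var}(\Phi)}{\chi},$$
where Var is the asymptotic variance with respect to $m$. Up to a constant factor, this is McMullen's Weil–Petersson metric [M1].

This construction is the model for the pressure metrics of He–Nie on hyperbolic components [HN] and of Bianchi–He on Misiurewicz families [BH]. Those papers construct distances. Their global geometry has remained undetermined even in the first case, $\mathcal B_2$, which is identified with the main cardioid.

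### The model metric

Write $\lambda=e^{2\pi i\tau}$, and let $s(\tau)$ be the length of a shortest nonzero vector of $\mathbb Z+\tau\mathbb Z$. The metric
$$\rho=\Big(\frac{s(\tau)^2}{\operatorname{Im}\tau}\Big)^{1/4}\frac{|d\tau|}{\operatorname{Im}\tau}$$
is $SL_2(\mathbb Z)$-invariant. It equals Ivrii's metric $\rho_{1/4}$ on the Ford horoballs and is comparable to it elsewhere.

We regard $\rho$ as a metric on the $\lambda$-disc by using this formula for $\operatorname{Im}\tau\le1$, and a multiple of $|d\lambda|$ for $|\lambda|\le e^{-2\pi}$. Its completion is
$$\mathbb D^*=\mathbb D\cup\{\text{roots of unity}\},$$
with horoballs as neighbourhoods of the added points [I, Lemma 1.1].

### Previous results

For $d=2$, Ivrii [I, Theorems 1.2 and 1.3] proved that
$$\|\dot f\|_{WP}\le C\rho(\dot\tau)\qquad(\operatorname{Im}\tau\le 1).\tag{1}$$
He proved the reverse inequality inside sufficiently small horoballs. He also showed that $\|\dot f\|_{WP}/\rho(\dot\tau)$ has a limit $C_q>0$ as $\tau\to p/q$ vertically. He posed three problems.

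* **Conjecture 1.** The two metrics are comparable on $\{\operatorname{Im}\tau<1\}$, so the completion adds only the cusps.
* **Conjecture 2.** $C_q$ is independent of $q$.
* **Question.** What is the completion for $d\ge3$? Are the added points precisely the geometrically finite parameters on the boundary of the main hyperbolic component of polynomials?

He, Lee and Park conjectured that the form is positive definite [HLP1]. In [HLP2] they proved this for $d=2$. For general $d$ they proved it in directions transverse to the level sets of $\lambda$, and in almost every tangent direction.

### New results

**Theorem A (systolic inequality).** There is an absolute constant $c>0$ such that, for every $d\ge2$ and every tangent vector at a point of $\mathcal B_d$ with $\operatorname{Im}\tau\le1$,
$$\operatorname{Var}(\Phi)\ \ge\ c\,s(\tau)\,\frac{|\dot\tau|^2}{(\operatorname{Im}\tau)^2},\qquad \|\dot f\|_{WP}\ge c\,(d-1)^{-1/4}\rho(\dot\tau).$$

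**Theorem B (Conjecture 1 is true).** The map $\lambda:\mathcal B_2\to(\mathbb D,\rho)$ is bi-Lipschitz. The Weil–Petersson completion of $\mathcal B_2$ is $\mathbb D^*$.

The *algebraic compactification* $\overline{\mathcal B}_d=\operatorname{Sym}^{d-1}(\overline{\mathbb D})$ allows $|a_j|=1$ [M2]. The corresponding factor of $f$ then becomes the constant $-a_j$. A point is thus a pair $(F,S)$, where $F$ is a Blaschke product and $S$ is the divisor of those $a_j$ on the circle. If $\deg F=1$, then $F$ is a rotation. Let $\widehat{\mathcal B}_d$ denote the Weil–Petersson completion.

**Theorem C.** Let $d\ge2$.

1. The Weil–Petersson form is positive definite, and $\mathcal B_d$ has infinite diameter.
2. The multiplier extends to a Lipschitz surjection $\hat\lambda:\widehat{\mathcal B}_d\to\mathbb D^*$.
3. The identity extends to a homeomorphism from $\hat\lambda^{-1}(\mathbb D)$ onto $\{(F,S)\in\overline{\mathcal B}_d:\deg F\ge2\}$.
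4. A point $(F,S)$ is the limit of a path of finite length in $\mathcal B_d$ if and only if $F$ is not an irrational rotation.

For $d\geq 3$, it follows that the completion is not confined to geometrically finite parameters (§6). This answers the second part of Ivrii's question negatively. We do not determine the internal structure of the fibres of $\hat\lambda$ over roots of unity when $d\ge3$.

**Theorem D (Conjecture 2 is false).** In the normalization above,
$$C_q^2=\sqrt\pi\,\Big[\frac25(2\log2-1)+\frac49(1-\log 2)\Big(1-\frac1{q^2}\Big)\Big].$$

The idea behind Theorem A is that $f$ is linearizable up to distance about $\operatorname{Im}\tau/s(\tau)$ from the circle, whatever its degree. At that scale the variance controls the infinitesimal conjugacy, and a Cauchy integral recovers $\dot\tau$ from it. Ivrii's bound (1) is used only for the upper bound in Theorem B.

## 2. The infinitesimal conjugacy

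Here $f_t$ is any smooth path of Blaschke products of degree $d$ fixing $0$. We use the coordinate $z=e^{ix}$ on the circle, and primes on functions on the circle denote $d/dx$. Norms and inner products without subscripts are those of $L^2(m)$. Put
$$J=|f'|=1+\sum_jP_j,\qquad P_j=\frac{1-|a_j|^2}{|z-a_j|^2},\qquad Y=\partial_t|_{0}\arg f_t,\qquad v=\partial_t|_0\arg h_t .$$

The lift of $h_t$ is the fixed point of a uniform contraction depending smoothly on $t$, so $v$ exists and is continuous. Differentiating $f_t\circ h_t=h_t\circ f$ gives
$$v\circ f-Jv=Y,\qquad \Phi=\frac{Y'+J'v}{J}.\tag{2}$$

The transfer operator $Lg(w)=\sum_{f(z)=w}g(z)/J(z)$ is the adjoint of the isometry $g\mapsto g\circ f$. For every $t$ we have $\sum_{f(z)=w}1/|f_t'(h_t(z))|=1$. Differentiating gives
$$L\Phi=0 .$$
Hence the functions $\Phi\circ f^k$ are orthogonal and have mean zero. With $\Phi_n=\sum_{k<n}\Phi\circ f^k$,
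$$\|\Phi_n\|=\sqrt n\,\|\Phi\|,\qquad \operatorname{Var}(\Phi)=\|\Phi\|^2 .\tag{3}$$

Let $\mathcal D(g)=-\int vg'\,dm$ be the distributional derivative of $v$. Since $(Lg)'=L((g/J)')$, equation (2) gives
$$\mathcal D(Lg)=-\int (Y+Jv)(g/J)'\,dm=\mathcal D(g)+\int\Phi g\,dm$$
for smooth $g$. Therefore
$$\mathcal D(g)=\mathcal D(L^ng)-\int\Phi_n\,g\,dm.\tag{4}$$

**Lemma 1.** If $g$ is smooth with mean zero, then
$$|\mathcal D(g)|^2\le2\|\Phi\|^2\operatorname{Re}\sum_{k\ge0}\langle g\circ f^k,g\rangle .$$

*Proof.* We use Gordin's martingale decomposition [G]. Since $f$ is a smooth expanding map, $L^kg\to0$ exponentially in $C^1$. Put $w=\sum_{k\geq0} L^kg$. By (4) and $L\Phi=0$,
$$\mathcal D(g)=-\int\Phi w\,dm=-\int\Phi\,\big(w-(Lw)\circ f\big)\,dm .$$
Since $Lw=w-g$, we have
$$\|w-(Lw)\circ f\|^2=\|w\|^2-\|Lw\|^2\le2\operatorname{Re}\langle w,g\rangle.$$
Apply Cauchy–Schwarz. ∎

Let $k_z(\xi)=(1-z\bar\xi)^{-1}$ be the Cauchy kernel. Testing against the powers of $\xi$ gives the classical identity $Lk_z=k_{f(z)}$. Define
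$$b(z)=\mathcal D(k_z)=\sum_{k\ge1}ik\,\hat v(k)z^k,\qquad N(\varrho)=\|b(\varrho\,\cdot)\| .$$
For $g$ holomorphic near $\overline{\mathbb D}$ and $\varrho<1$,
$$\mathcal D(g(\varrho\,\cdot))=\langle g,b(\varrho\,\cdot)\rangle.\tag{5}$$
Applying (4) to $k_z$ gives
$$b=b\circ f^n-(\Phi_n)_+,\tag{6}$$
where $(\cdot)_+$ is the orthogonal projection onto the Hardy space $H^2$.

## 3. Proof of Theorem A

All constants in this section are absolute. Put
$$\varepsilon=\operatorname{Im}\tau\le1,\qquad s=s(\tau),\qquad R=\varepsilon/s.$$
The lattice $\Gamma=\mathbb Z+\tau\mathbb Z$ has covolume $\varepsilon$. So $\varepsilon\le s\le1$ and $s^2\le2\varepsilon/\sqrt3$. It follows that
$$\sqrt{\varepsilon/2}\le R\le1,\qquad s\le 2R.$$

The lattice lies on parallel lines at distance $R$ from one another, with spacing $s$ along each. Thus *every point of $\mathbb C$ is within $2R$ of $\Gamma$*. Also $\operatorname{dist}(k\tau,\mathbb Z)\ge s$ for $k\ge1$, so
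$$|1-\lambda^k|\ge cs\qquad(k\ge1).\tag{7}$$

### A large linearization disc

**Lemma 2.** There are an absolute constant $A\geq1$ and a univalent map $\psi:\mathbb D\to\mathbb D$ such that $\psi(0)=0$, $f(\psi(w))=\psi(\lambda w)$, and
$$\psi(\mathbb D)\supset\{|z|\le r\},\qquad r:=e^{-AR}.$$

*Proof.* By Landau's theorem, $f$ is univalent on $D_0=\{|z|<r_0\}$, where
$$r_0=\frac{|\lambda|}{1+\sqrt{1-|\lambda|^2}},\qquad \log\frac1{r_0}\le C\sqrt\varepsilon\le CR.$$
The disc $D_0$ is forward invariant. So the Koenigs map $\lim\lambda^{-n}f^n$ sends $D_0$ conformally onto a bounded domain $\Omega_0$ with $\lambda\Omega_0\subset\Omega_0$. Let $\psi_0:\Omega_0\to D_0$ be its inverse. Put
$$\Omega=\{\omega:e^{2\pi i\omega}\in\Omega_0\},\qquad G(\omega)=\frac1{2\pi}\log\frac{r_0}{|\psi_0(e^{2\pi i\omega})|}.$$
Then $G$ is the imaginary part of a conformal map of $\Omega$ onto the upper half-plane. Koebe's quarter theorem gives
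$$G(\omega)\le2\operatorname{dist}(\omega,\partial\Omega)\,|\nabla G(\omega)|.$$

Choose $\omega_0\notin\Omega$ with maximal imaginary part $H$. The complement of $\Omega$ is invariant under translation by $\pm1$ and by $-\tau$. So it contains every point of $\omega_0+\Gamma$ of height at most $H$.

Let $\omega$ lie on the line $\operatorname{Im}\omega=H+R$. A point of $\omega_0+\Gamma$ within $2R$ of $\omega-3iR$ has height at most $H$. Hence $\operatorname{dist}(\omega,\partial\Omega)\le5R$, and $G\le10R|\nabla G|$ on this line.

Let $\omega_1$ maximize the periodic function $G$ on the line. The horizontal derivative vanishes at $\omega_1$. We bound the vertical derivative on both sides, using $w=e^{2\pi i\omega}$.

* The function $G-\operatorname{Im}\omega$ is harmonic in $w$ on the whole disc $|w|<e^{-2\pi H}$. By the maximum principle, the vertical derivative of $G$ at $\omega_1$ is at most $1$.
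* Extended by zero, $G$ is subharmonic in $w\neq 0$ and vanishes for large $|w|$. So $G\le G(\omega_1)$ below the line, and the vertical derivative at $\omega_1$ is at least $0$.

Thus $|\nabla G(\omega_1)|\le1$, and $G\le10R$ on the whole line. The map $\psi(w)=\psi_0(e^{-2\pi(H+R)}w)$ therefore satisfies $|\psi|\ge r_0e^{-20\pi R}$ on the unit circle. ∎

### Regularity at scale $R$

Put $E=\|\Phi\|/\sqrt s$. Let $v_\varrho(x)$ be the value at $\varrho e^{ix}$ of the Poisson extension of $v$.

**Lemma 3.** We have $N(r)\le CE$, $\ \|v_r'\|\le CE$, and $\|v-v_r\|\le CRE$.

*Proof.* Let $p$ be a polynomial with $p(0)=0$. Put $g=p(r\,\cdot)$ and $U=\sum_{k\ge0}g\circ f^k$, which is holomorphic in $\mathbb D$. If $g\circ\psi=\sum_{j\ge1}c_jw^j$, then
$$U\circ\psi=\sum_{j\ge1} \frac{c_j}{1-\lambda^j}w^j.$$
Apply Littlewood's subordination principle twice, together with Lemma 2 and (7):
$$\|U(r\,\cdot)\|\le\|U\circ\psi\|\le\frac Cs\|g\circ\psi\|\le\frac Cs\|p\| .$$
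Since $\sum_k\langle g\circ f^k,g\rangle=\langle U(r\,\cdot),p\rangle$, Lemma 1 gives $|\mathcal D(g)|\le CE\|p\|$. By (5), $N(r)\le CE$. The second bound follows because $\|v_r'\|=\sqrt2N(r)$.

For $|z|\le r$, Lemma 2 and the Schwarz lemma give $|f^n(z)|\le|\lambda|^n$. Take $n_0=\lceil A/(\pi s)\rceil\le C/s$. Then $|f^{n_0}|\le r^2$ on $|z|=r$. The maximum principle for $f^{n_0}(z)/z^2$ gives
$$|f^{n_0}(z)|\le|z|^2\qquad(r\le|z|\le1).$$
By (6), (3) and subordination, $N(\varrho)\le N(\varrho^2)+CE$ for $r\le\varrho<1$. Iterating,
$$N(e^{-y})\le CE\big(1+\log(AR/y)\big)\qquad(0<y\le AR).$$
Finally,
$$\|v-v_r\|\le\int_0^{AR}\|\partial_yv_{e^{-y}}\|\,dy=\sqrt2\int_0^{AR}N(e^{-y})\,dy\le CRE .\qquad∎$$

### Recovering the multiplier

Choose integers $n,l$ with $|n\tau-l-3iR|\le2R$. Then
$$1/s\le n\le5/s,\qquad |\lambda^n|\ge e^{-10\pi},\qquad |1-r\lambda^n|\le CR.$$
Keep $n$ and $r$ fixed as $t$ varies, and put
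$$B_t(z)=\frac{f_t^n(z)}z,\qquad g_t=\frac1{1-rB_t}.$$
By the mean value property, $\int g_t\,dm=(1-r\lambda_t^n)^{-1}$. Hence
$$\Big|\int\dot g\,dm\Big|\ge c\,\frac{n|\dot\tau|}{R^2}.\tag{8}$$

Equation (2) for $f^n$ reads $\dot B=iB\,(v\circ f^n-v)-vB'$ on the circle. So
$$\int\dot g\,dm=\mathcal D(g)+i\int\frac{rB\,(v\circ f^n-v)}{(1-rB)^2}\,dm.\tag{9}$$
On the circle, $|1-rB|^2=(1-r)^2+r|1-B|^2$. Thus
$$|1-rB(z)|\ge c\big(R+|f^n(z)-z|\big).\tag{10}$$
In particular $|g|\le C/R$. We show that both terms on the right of (9) are $O(E/R)$.

*First term.* On the fibre $f^{-n}(w)$ we have $g=k_{rw}$. Therefore
$$L^ng(w)=k_{f^n(rw)}(w)=\frac1{1-rB(rw)}=g(rw).$$
By (4), (5), (3) and Lemma 3,
$$|\mathcal D(g)|\le\|g\|\big(N(r)+\sqrt n\|\Phi\|\big)\le CE/R .$$

*Second term.* Write $v=v_r+(v-v_r)$. By (10) and the invariance of $m$, the part $v-v_r$ contributes at most $CR^{-2}\|v-v_r\|\le CE/R$. For the smooth part,
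$$|v_r(f^n(z))-v_r(z)|\le C|f^n(z)-z|\,\mathcal M(v_r')(z),$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. By (10) and the maximal theorem, this part contributes at most $CR^{-1}\|v_r'\|\le CE/R$.

Comparing with (8),
$$|\dot\tau|\le CER/n\le CE\varepsilon=C\varepsilon\|\Phi\|/\sqrt s .$$
By (3), this is the first inequality of Theorem A.

For the second, Jensen's formula gives
$$\int\log(1+P_j)\,dm=\log\big(1+\sqrt{1-|a_j|^2}\big).\tag{11}$$
Since $\sum_j\log(1/|a_j|)=2\pi\varepsilon$, we obtain
$$\chi\le\sum_j\sqrt{1-|a_j|^2}\le\sqrt{4\pi(d-1)\varepsilon}.$$
Dividing the first inequality by $\chi$ completes the proof. ∎

## 4. Multipliers bounded away from the circle

Fix $\kappa<1$. In this section $|\lambda|\le\kappa$, and constants depend on $d$ and $\kappa$. Some $a_j$ has $|a_j|\le\kappa^{1/(d-1)}$, so $J\ge1+c$. Since $\int J\,dm=d$, we have $c\le\chi\le\log d$.

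The next lemma is a quantitative, infinitesimal counterpart of Shub–Sullivan rigidity [SS].

**Lemma 4.** For $1\le k\le d-1$ we have $|\dot p_k|\le C\|\dot f\|_{WP}$.

*Proof.* Put $\sigma(z)=|z|/(1-|z|)$. The Schwarz–Pick bound
$$|f(z)|\le|z|\frac{|z|+\kappa}{1+\kappa|z|}$$
gives $\sigma\circ f\le\frac{1+\kappa}2\sigma$. Since $\Phi$ has mean zero, Cauchy–Schwarz gives
$$\Big|\int\Phi k_z\,dm\Big|\le\|\Phi\|\frac{|z|}{\sqrt{1-|z|^2}}\le\|\Phi\|\,\sigma(z)^{1/2}.$$
Summing (6), with $n=1$, along the orbit of $z$ gives $|b(z)|\le C\|\Phi\|\sigma(z)^{1/2}$. Hence the function
$$\tilde v(x):=v(x)-\hat v(0)=2\operatorname{Im}\int_0^1b(\varrho e^{ix})\frac{d\varrho}{\varrho}$$
satisfies $\|\tilde v\|_\infty\le C\|\Phi\|$.

For maps in $\mathcal B_d$,
$$\arg f(e^{ix})=d\cdot x+2\operatorname{Im}\sum_{k\ge1}\frac{\bar p_k}{k}e^{ikx}.$$
So $\int Y\,dm=0$ and $|\dot p_k|\le k\|Y\|_{L^1}$. By (2),
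$$Y=\tilde v\circ f-J\tilde v-\hat v(0)(J-1).$$
Integrating gives $|\hat v(0)|\le C\|\Phi\|$. The same identity then gives $\|Y\|_{L^1}\le C\|\Phi\|$. ∎

**Lemma 5.** Suppose $f$ and $\tilde f$ have multipliers of modulus at most $\kappa$, and $|a_j-\tilde a_j|\le\delta$ for all $j$. If $\delta$ is small enough, then $d_{WP}(f,\tilde f)\le C\delta^{1/4}$.

*Proof.* First consider a tangent vector with $|\dot a_j|\le1$ at a map with $1-|a_j|\ge\delta$ for all $j$. Put $Q(z)=\max_j|z-a_j|^{-1}$. Direct differentiation gives
$$|Y|\le CQ,\qquad|Y'|\le CQ^2,\qquad|J'|\le2QJ,\qquad J\ge1+\delta Q^2 .$$
By (2), $\|v\|_\infty\le C\|Y/J\|_\infty\le C\delta^{-1/2}$. Using (2) again, $|v|\le C(\delta^{-1/2}+Q)/J$. Hence
$$|\Phi|\le C\,\frac{Q^2+\delta^{-1/2}Q}{1+\delta Q^2}\le C\delta^{-1/2}(Q^{-2}+\delta)^{-1/2}.$$
Squaring and integrating gives $\|\dot f\|_{WP}\le C\delta^{-3/4}$.

Now multiply all zeros of $f$ by a factor decreasing from $1$ to $1-\delta$, and do the same for $\tilde f$. Each path has length at most $C\int_0^\delta y^{-3/4}dy\le C\delta^{1/4}$.

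Join the resulting zeros by straight segments. Along this last path $|\lambda|\le\kappa+(d-1)\delta\le(1+\kappa)/2$. Its length is at most $C\delta\cdot\delta^{-3/4}$. ∎

## 5. Approaching a rational rotation

Fix $\alpha=2\pi p/q$ with $p,q$ coprime. Call $\zeta=(\zeta_1,\dots,\zeta_{d-1})\in\mathbb R^{d-1}$ *generic* if the numbers $q\zeta_j$ are distinct modulo $2\pi$. For small $\delta>0$ put $a=(1-\delta)/(1+\delta)$ and
$$f_{\delta,\zeta}(z)=e^{i\alpha}z\prod_j\frac{a-e^{-i\zeta_j}z}{1-ae^{-i\zeta_j}z}.$$
A rotation depending smoothly on $\zeta$, and not on $\delta$, conjugates this map into $\mathcal B_d$. This does not affect $\|\Phi\|$ or $\chi$.

Put
$$x_j=x-\zeta_j\in(-\pi,\pi],\qquad y_j=\cot(x_j/2),\qquad t_j=\delta y_j,\qquad K_j=1+y_j^2.$$
On the circle,
$$f(x)=x+\alpha-2\sum_j\arctan t_j \pmod{2\pi},\qquad P_j=\frac{\delta K_j}{1+t_j^2}.$$
Consider a tangent vector $(\dot\delta,\dot\zeta)=(\beta\delta,\dot\zeta)$ with $|\beta|,|\dot\zeta_j|\le1$. Direct differentiation and (2) give
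$$Y=-\sum_j\Big(\dot\zeta_jP_j+\frac{2\beta t_j}{1+t_j^2}\Big),\qquad
J\Phi=\sum_jP_j\,\frac{\beta(1-t_j^2)-(1-\delta^2)\,y_j\,(v-\dot\zeta_j)}{1+t_j^2}.\tag{12}$$

Below, $\zeta$ ranges over a compact set of generic points, on which the constants may depend. A bar denotes the average over translations by multiples of $2\pi/q$. Put
$$X=-2\sum_jy_j,\qquad \bar X=-2\sum_j\cot(qx_j/2),\qquad W=\frac1{1+\bar X^2}.$$
In degree two, $\bar X$ is, up to scale, the limiting vector field used in [I]. We control the convergence to it by a maximum principle.

Call a smooth $2\pi/q$-periodic function $u$ *admissible* if $u(\zeta_j)=\dot\zeta_j$ and $u'(\zeta_j)=\beta/2$ for all $j$. For such $u$, the poles cancel in
$$T_u=\sum_jK_j(u-\dot\zeta_j)+X(\beta-u'),$$
so $T_u$ is smooth.

**Lemma 6.** For admissible $u$,
$$|v-u|\le C\|\overline{T_u}\|_\infty W+C_u\delta .$$
Here $C$ is independent of $u$, and $C_u$ depends only on finitely many derivatives of $u$.

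*Proof.* Put $\mathcal Ag=Jg-g\circ f$, so that $\mathcal Av=-Y$. If $g$ is continuous and $\mathcal Ag\ge0$, then $g\ge0$. To see this, evaluate at a minimum of $g$ and use $J>1$.

Applying $\mathcal A$ to the constant $\delta$ gives
$$\theta:=\mathcal A\delta=\sum_j\frac{\delta^2+t_j^2}{1+t_j^2}\asymp\delta^2+\sum_j\min(1,t_j^2).$$
We claim that
$$Y+\mathcal Au=\sum_j\Big(P_j(u-\dot\zeta_j)-\frac{2\beta t_j}{1+t_j^2}\Big)+u-u\circ f=\delta T_u+O(\theta).$$
Where all $|t_j|\le1$, this follows from Taylor's formula, the periodicity of $u$, and the bound $\delta K_j|u-\dot\zeta_j|=O(1)$. Where some $|t_j|>1$, we have $\theta\ge1/2$, and all terms are bounded because $P_j|x_j|=O(1)$.

Similarly, every smooth $w$ satisfies
$$\mathcal A(\delta w)=\delta\big(w-w(\cdot+\alpha)\big)+O(\theta).$$
The function $w_u=-\frac1q\sum_{l=0}^{q-1}l\,T_u(\cdot+l\alpha)$ solves $w_u-w_u(\cdot+\alpha)=T_u-\overline{T_u}$. Hence
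$$Y+\mathcal A(u-\delta w_u)=\delta\,\overline{T_u}+O(\theta).\tag{13}$$

The function $W$ is admissible for the zero tangent vector. Since $\bar X'\ge c(1+\bar X^2)$,
$$\overline{T_W}=\bar X'W-\bar XW'=\frac{\bar X'\,(1+3\bar X^2)}{(1+\bar X^2)^2}\ge c_0>0 .$$
So (13) gives $\mathcal A(W-\delta w_W)\ge c_0\delta-C\theta$.

Take $M=\|\overline{T_u}\|_\infty/c_0$. If $C'$ is large enough, depending on $u$, then $\mathcal A$ is nonnegative on both functions
$$M(W-\delta w_W)+C'\delta\pm(v-u+\delta w_u).$$
Both functions are therefore nonnegative. ∎

**Lemma 7.** For the tangent vectors above, $\|\dot f\|_{WP}\le C\delta^{1/4}$.

*Proof.* By genericity we can choose admissible functions $u$ with uniformly bounded derivatives. Since $W=O(x_j^2)$, Lemma 6 gives
$$v-\dot\zeta_j=\beta x_j/2+O(x_j^2+\delta),\qquad y_j(v-\dot\zeta_j)=\beta+O(|x_j|+|t_j|).$$
We also have $P_j/J\le C\min(1,\delta/x_j^2)$. By (12),
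$$|\Phi|\le C\sum_j\min(1,\delta/x_j^2)\big(|x_j|+\min(1,|t_j|)\big)\le C\sum_j\frac\delta{|x_j|+\delta}.$$
So $\|\Phi\|^2\le C\delta$. By (11), $\chi\ge c\sqrt\delta$. ∎

### Proof of Theorem D

Take $d=2$, $\zeta=\dot\zeta=0$ and $\beta=1$, and drop the index $j$.

**Step 1: reduction to an admissible function.** Each fibre $\{x,x^*\}$ of $f$ satisfies
$$\frac1{J(x)}+\frac1{J(x^*)}=1,\qquad\frac{\Phi(x)}{J(x)}+\frac{\Phi(x^*)}{J(x^*)}=0 .$$
Eliminating the point with $J>2$ gives
$$\|\Phi\|^2=\int_{\{J\le2\}}\Phi^2\,\frac JP\,dm.$$
Here $\{J\le2\}=\{y^2\le1/\delta\}$. By (12),
$$\frac{\|\Phi\|^2}\delta=\int_{\{y^2\le1/\delta\}}\big(1-t^2-(1-\delta^2)yv\big)^2\,\frac{K\,dm}{J(1+t^2)^3}.$$

Let $u$ be admissible. On the domain of integration, Lemma 6 shows that the expression being squared differs from $1-yu$ by at most
$$C\|\overline{T_u}\|_\infty|y|W+C_u\delta(1+|y|).$$
We have $K\,dm=|dy|/\pi$. So the last term has $L^2(K\,dm)$-norm $O(\delta^{1/4})$ on this domain. Also $yW\in L^2(K\,dm)$.

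Put $I(u)=\int(1-yu)^2K\,dm$. The triangle inequality and dominated convergence give
$$\limsup_{\delta\to0}\Big|\frac{\|\Phi\|}{\sqrt\delta}-\sqrt{I(u)}\Big|\le C\|\overline{T_u}\|_\infty .\tag{14}$$

**Step 2: choice of $u$.** Put $\xi=\cot(qx/2)$, so that $\bar X=-2\xi$ and $\overline{T_u}=\bar X'u+\bar X(1-u')$. For $0<\eta<1$, the function
$$u_\eta=\frac{\xi}{q(1-\eta^2)}\log\frac{1+\xi^2}{\eta^2+\xi^2}$$
is admissible. Differentiation gives
$$\overline{T_{u_\eta}}=-\frac{2\xi\eta^2}{\eta^2+\xi^2},\qquad\|\overline{T_{u_\eta}}\|_\infty\le\eta .$$
As $\eta\to0$, the functions $u_\eta$ converge boundedly to $u_0=\xi\ell/q$, where $\ell=\log(1+\xi^{-2})$. Moreover $1-yu_\eta=O(x^2)$ uniformly near $x=0$. So $I(u_\eta)\to I(u_0)$, and (14) gives
$$\|\Phi\|^2/\delta\to I(u_0).$$

**Step 3: the integral.** We have $\bar y=\xi$, together with $K=-2y'$, $Ky=-K'$ and $Ky^2=(2K''-K)/3$. Hence
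$$\bar K=q(1+\xi^2),\qquad\overline{Ky}=q^2\xi(1+\xi^2),\qquad\overline{Ky^2}=(1+\xi^2)\Big(q^3\xi^2+\frac{q^3-q}3\Big).$$
Average the integrand of $I(u_0)$ and change variables to $\xi$. This gives
$$I(u_0)=\frac q\pi\int_{\mathbb R}\Big[(1-\xi^2\ell)^2+\frac{1-q^{-2}}3\,\xi^2\ell^2\Big]d\xi .$$
Now use
$$\ell=\int_0^1\frac{2\mu\,d\mu}{\xi^2+\mu^2},\qquad 1-\xi^2\ell=\int_0^1\frac{2\mu^3\,d\mu}{\xi^2+\mu^2}.$$
Integrating first in $\xi$,
$$\int_{\mathbb R}(1-\xi^2\ell)^2d\xi=4\pi\iint_{[0,1]^2}\frac{\mu^2\nu^2}{\mu+\nu}\,d\mu\,d\nu=\frac{4\pi}5(2\log2-1),$$
$$\int_{\mathbb R}\xi^2\ell^2d\xi=4\pi\iint_{[0,1]^2}\frac{\mu\nu}{\mu+\nu}\,d\mu\,d\nu=\frac{8\pi}3(1-\log2).$$

**Step 4: normalization.** Here $\tau=p/q+i\varepsilon$ and $\delta=\tanh(\pi\varepsilon)$. For small $\varepsilon$ we have $s(\tau)=q\varepsilon$, so $\rho(\dot\tau)^2\sim q\sqrt\varepsilon$. By (11), $\chi\sim2\sqrt\delta$. Therefore
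$$C_q^2=\frac{\sqrt\pi}{2q}\,I(u_0),$$
which is the stated value. ∎

## 6. Completions

### Proof of Theorem B

By Lemma 4 the Weil–Petersson form is positive definite. It is continuous, so it is comparable to $\rho$ on the compact disc $|\lambda|\le e^{-2\pi}$. On the rest of $\mathcal B_2$, combine Theorem A with (1). ∎

### Proof of Theorem C

**The multiplier is Lipschitz.** Positive definiteness is Lemma 4. The map $\lambda:\mathcal B_d\to(\mathbb D,\rho)$ is Lipschitz by Theorem A where $|\lambda|\ge e^{-2\pi}$. Elsewhere it is Lipschitz by Lemma 4, since $\lambda$ is a polynomial in $p_1,\dots,p_{d-1}$. So it extends to a Lipschitz map $\hat\lambda:\widehat{\mathcal B}_d\to\mathbb D^*$.

**Infinite diameter.** Since $\lambda$ maps onto $\mathbb D$, it suffices to treat $(\mathbb D,\rho)$. Put $\ell_{p/q}=|q\tau-p|^2/\operatorname{Im}\tau$, including the case $p/q=1/0$. Three facts hold:

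* Every $\tau$ has some $\ell_{p/q}\le2/\sqrt3$.
* By invariance, crossing a shell $\{2/\sqrt3\le\ell_{p/q}\le2\}$ costs at least a fixed positive length.
* Two distinct horoballs $\{\ell_{p/q}<2\}$ meet only if the fractions are Farey neighbours.

So a path of length $T$ from $\operatorname{Im}\tau=1$ to the horoball at $p/q$ yields a path of length $O(T+1)$ from $1/0$ to $p/q$ in the Farey graph. That graph has infinite diameter. This proves part 1.

**Part 3.** Let $\kappa<\kappa'<1$. Since $\lambda$ is Lipschitz, every sufficiently short path starting in $\{|\lambda|\le\kappa\}$ stays in $\{|\lambda|\le\kappa'\}$. By Lemma 4, the inclusion of $(\{|\lambda|\le\kappa\},d_{WP})$ into the compact space $\overline{\mathcal B}_d$ is uniformly continuous. By Lemma 5, so is its inverse.

The inclusion therefore extends to a homeomorphism between the closures, and this extension preserves $\lambda$. Let $\kappa\to1$, and note that $|F'(0)|<1$ exactly when $\deg F\ge2$. This proves part 3.

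**Part 4.** If $\deg F\ge2$, the radial path in the proof of Lemma 5 reaches $(F,S)$ in finite length.

Along any path of finite length, $\lambda$ converges in $\mathbb D^*$. Since $\rho\ge c|d\lambda|$, this limit is also the Euclidean limit. So $F$ cannot be an irrational rotation.

Finally, let $F(z)=e^{2\pi ip/q}z$ and $S=\sum_j[e^{i\zeta_j}]$. Put
$$\zeta(\sigma)=\zeta+\sigma\,(1,2,\dots,d-1).$$
This is generic for $0<\sigma\le\sigma_0$, if $\sigma_0$ is small. Put $\sigma_n=2^{-n}\sigma_0$, and let $M_n$ be the constant of Lemma 7 for $\sigma\in[\sigma_{n+1},\sigma_0]$. Choose $\delta_n\downarrow0$ so fast that $\sum M_n\delta_n^{1/4}<\infty$.

At stage $n$, move $\sigma$ from $\sigma_n$ to $\sigma_{n+1}$ with $\delta=\delta_n$. Then decrease $\delta$ to $\delta_{n+1}$. By Lemma 7, this stage has length $O(M_n\delta_n^{1/4})$. The whole path has finite length and converges to $(F,S)$.

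This proves part 4. It also shows that $\hat\lambda$ is surjective, which completes part 2. ∎

### Geometrically infinite parameters

Mating with $z^d$ identifies $\mathcal B_d$ with the main hyperbolic component $\mathcal H_d$ of monic centred polynomials, preserving the attracting multiplier [Mi].

**Corollary.** Every polynomial in $\partial\mathcal H_d$ with an attracting fixed point in $\mathbb C$ is the limit of a Weil–Petersson Cauchy sequence. For $d\ge3$, uncountably many of these polynomials are not geometrically finite.

*Proof.* A sequence in $\mathcal H_d$ converging to such a polynomial has $|\lambda|\le\kappa$ for some $\kappa<1$. By part 3 of Theorem C, it has a Cauchy subsequence.

For $d\ge3$, consider the family $z^{d-1}(z+c)$, centred by a translation. The parameters $c$ for which it lies in $\mathcal H_d$ form a nonempty bounded open set. The boundary of this set is uncountable. It consists of non-hyperbolic maps in $\partial\mathcal H_d$ with a superattracting fixed point.

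A geometrically finite non-hyperbolic member of the family has a parabolic cycle or a preperiodic free critical point. These conditions are given by countably many algebraic equations in $c$. None holds identically, since the free critical point escapes for large $|c|$. So only countably many of the boundary parameters are geometrically finite. ∎
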